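# The Corti–Mella conjecture on quartic 3-folds with $cA_1$ points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corti and Mella conjectured that every factorial quartic 3-fold with only $cA_1$ singularities is birationally rigid. We give a counterexample with a single singular point. We then prove the conjecture under one extra hypothesis: the quartic does not contain the vertex line of any of its tangent cones of rank 3. We also prove that a factorial terminal quartic with a singularity worse than $cA_1$ is never birationally rigid.

## 1 Introduction

A factorial quartic $X\subset\mathbb P^4$ with terminal singularities is *birationally rigid* if every Mori fibre space birational to $X$ is isomorphic to $X$. A singular point is of type $cA_1$ if it is analytically $xy+z^2+t^N=0$ with $N\ge2$. We are concerned with the following statement.

**1.1 Conjecture** (Corti and Mella [CM, 1.3]). *A factorial quartic 3-fold whose singular points are all of type $cA_1$ is birationally rigid.*

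Rigidity was proved for smooth quartics by Iskovskikh and Manin [IM], for general quartics with one node by Pukhlikov [Pu88], and for factorial nodal quartics by Mella [Me]. More recently Pukhlikov [Pu24, Pu25] treated the general members of three further families: one point with $N=3$, one point with $N=4$, and one point with $N=3$ together with a node. The analogue of 1.1 for sextic double solids is a theorem of Krylov, Okada, Paemurru and Park [KOPP]. For quartics the conjecture is false.

**1.2 Theorem.** *The quartic*
$$X:\quad x_0^2(x_2x_4+x_3^2)+x_1^3x_4+x_1x_2^3+x_3^4+x_4^4=0$$
*is factorial and has a single singular point, analytically $xy+z^2+t^{10}=0$. It is birational to a terminal $\mathbb Q$-factorial Fano hypersurface $X_9\subset\mathbb P(1,1,1,3,4)$ of Picard rank 1, and it is not birationally rigid.*

When $N\ge3$, the tangent cone at a $cA_1$ point is a quadric of rank 3 in $\mathbb P^4$. We call its singular locus the *vertex line* of the point. The quartic in 1.2 contains its vertex line, and every counterexample must contain one.

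**1.3 Theorem.** *Let $X$ be a factorial quartic 3-fold with only $cA_1$ points. If no vertex line lies on $X$, then $X$ is birationally rigid.*

There is no restriction on the number of singular points or on $N$. The hypothesis is automatic when $N\le3$ at every singular point. It also holds in the families of [Pu24, Pu25], so 1.3 contains all the rigidity results for quartics listed above. We do not determine which quartics containing a vertex line are rigid.

Abban and Kaloghiros [AK, 1.3] conjectured in addition that having only $cA_1$ points is necessary for rigidity. Their evidence was a series of examples, extending the general $cA_2$ quartic of [CM]. This implication is true.

**1.4 Theorem.** *A factorial terminal quartic 3-fold with a singular point not of type $cA_1$ is not birationally rigid.*

### Contents of this paper

Section 2 proves Theorems 1.2 and 1.4 and is independent of what follows. For Theorem 1.3 we show that every Sarkisov link from $X$ returns to $X$. Section 3 sets up the exclusion methods, Section 4 applies them to curves, and Section 5 applies them to points.

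It is stated in [Me, §2] that on a factorial quartic with $cA_1$ points, the only curves that can be maximal centres are lines. One type of conic has to be added, even for nodal quartics (Example 4.6). We therefore treat curves in full. The extra link returns to $X$, so Mella's rigidity theorem stands.

### Conventions and assumptions

We work over $\mathbb C$. Gorenstein terminal 3-fold singularities are exactly the isolated cDV points [Re]. We write $f$ for the equation of $X$ and $A=-K_X$. If $X$ is factorial then $\operatorname{Cl}X=\mathbb ZA$ by Lefschetz, so its hyperplane sections are integral and it contains no plane. Intersection numbers on a surface are taken on its normalisation, in Mumford's sense.

## 2 Nonrigid quartics

**2.1 Proof of Theorem 1.2.** Write $f=x_0^2q+g$, where $q=x_2x_4+x_3^2$.

*Step 1: the singular locus.* The partial derivatives of $f$ are
$$2x_0q,\quad 3x_1^2x_4+x_2^3,\quad x_0^2x_4+3x_1x_2^2,\quad 2x_3(x_0^2+2x_3^2),\quad x_0^2x_2+x_1^3+4x_4^3 .$$
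Suppose they all vanish. If $x_0=0$, then $x_3=0$ and $x_1x_2=0$, which forces every coordinate to vanish. So put $x_0=1$. If $x_3=0$, then $x_2x_4=0$, and we get only $P=(1:0:0:0:0)$.

Otherwise $x_3^2=-1/2$, and successively
$$x_2x_4=\tfrac12,\qquad x_1x_2^3=-\tfrac16,\qquad x_1^3x_4=\tfrac1{18},\qquad x_4^4=-\tfrac5{36}.$$
The first three equations give $x_4^{10}=-3/128$, so $x_4^{20}>0$. The last gives $x_4^{20}<0$. Hence $P$ is the only singular point.

Near $P$, the critical point of $f$ on the slice $x_1=\text{const}$ has $x_3=0$, $x_2=-x_1^3+\cdots$ and $x_4=-3x_1^7+\cdots$. The critical value is $-x_1^{10}+\cdots$. By the Morse lemma with a parameter, the germ is $xy+z^2+t^{10}=0$.

*Step 2: factoriality.* The involution $\iota\colon x_0\mapsto-x_0$ acts as $-1$ on the chart at $P$. The Morse lemma holds equivariantly, so we may assume that $\iota$ acts as $-1$ on $x,y,z,t$. The class group of the analytic germ is $\mathbb Z$, generated by $\{x=z+it^5=0\}$. Thus $\iota$ acts trivially on this group.

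Projection from $P$ has degree 2, with Galois involution $\iota$. Its fibres are finite away from the cone $T=\{q=g=0\}=\operatorname{div}q$. This cone is a prime divisor. Indeed, it has no component in $x_4=0$, and on $x_4=1$ it is given by the irreducible polynomial $x_1^3-x_1x_3^6+x_3^4+1$.

Let $D\ne T$ be a prime divisor. Pulling back the equation of its image in $\mathbb P^3$ shows that $D+\iota D$ is $\mathbb Q$-Cartier. The local class of $D$ at $P$ is therefore torsion, hence zero. So $D$ is Cartier.

*Step 3: the second model.* In $\mathbb P(1,1,1,3,4)_{e,u,z,t,s}$ let
$$X_9:\quad s^2u+t^3+t(ue-z^2)^3+z^4e^5+e^9=0 .$$
Setting $x_4=e=1$ and $(s,t,z,u)=(x_0,x_1,x_3,x_2+x_3^2)$ gives an isomorphism
$$X\smallsetminus\{x_4=0\}\simeq X_9\smallsetminus\{e=0\}.$$
By Steps 1 and 2, this affine variety is smooth and has trivial class group.

On $e=0$, the partial derivatives with respect to $u,t,z$ are $s^2$, $3t^2-z^6$ and $-6tz^5$. So $X_9$ is quasismooth away from the coordinate point $P_u$. The only singular point of the ambient space lying on $X_9$ is $P_s$, which is a terminal point of type $\frac14(1,1,3)$.

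At $P_u$, the section $z=0$ is $s^2+t^3+te^3+e^9=0$, a Du Val point of type $E_7$. Thus $P_u$ is an isolated cDV point, and $X_9$ is terminal.

The boundary $\{e=s^2u+t^3-tz^6=0\}$ is a prime $\mathbb Q$-Cartier divisor, and it generates $\operatorname{Cl}X_9$. Finally, $-K_{X_9}=\mathcal O(1)$ has degree $3/4$. So $X_9$ is a Mori fibre space birational to $X$ and not isomorphic to it. ∎

**2.2 Proof of Theorem 1.4.** Place the given point at $(1:0:0:0:0)$. Then
$$f=x_0^2l_1l_2+x_0c+g,$$
where $l_1,l_2,c,g$ are forms in $x_1,\dots,x_4$, and $l_1,l_2$ are nonzero linear forms, either independent or equal. If they are equal, the cDV condition gives $l_1\nmid c$.

*Case 1: $c=l_1a_1+l_2a_2$.* Here $l_1,l_2$ are independent. Putting $y=x_0l_1$ shows that the general section $l_2=\lambda l_1$ is birational to
$$\{\lambda y^2+(a_1+\lambda a_2)y+g=0\}\subset\mathbb P(1,1,1,2).$$
This surface has anti-ample dualising sheaf, so it is uniruled. A relative minimal model program for the pencil gives a Mori fibre space with a base of positive dimension.

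*Case 2: $c\notin(l_1,l_2)$.* We use the model of Corti and Mella [CM, §2],
$$V=\{y_1y_2=g,\quad l_2y_1+l_1y_2+c=0\}\subset\mathbb P(1,1,1,1,2,2).$$
The substitution $y_1=x_0l_1$ identifies $V$ with $X$ over $l_1\neq0$. Since $l_1\nmid g$, the locus $l_1=0$ on $V$ has dimension 2. So $V$ is an integral complete intersection with $\omega_V=\mathcal O(-1)$. The projection $V\dashrightarrow\mathbb P^3$ is undefined only at two points, both of type $\frac12(1,1,1)$.

Take a terminal $\mathbb Q$-factorial model $\widetilde V\to V$ with relatively nef canonical class. It extracts no divisor over those two points. By the negativity lemma, $-K_{\widetilde V}$ is the pullback of $\mathcal O(1)$ plus an effective divisor. Run the minimal model program on $\widetilde V$ to reach a Mori fibre space $V'$, and suppose that $V'\simeq X$.

The map $V'\dashrightarrow\mathbb P^3$ is then given by hyperplane sections and has degree 2. So it is the projection from a double point of a quartic $x_0'^2q'+x_0'c'+g'=0$.

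The discriminant $c'^2-4q'g'$ is square-free. A repeated factor not dividing $q'$ would make $V'$ singular along a surface. A repeated factor $h$ dividing $q'$ would divide $c'$, and then either $V'$ is reducible, or $q'\in\mathbb Ch^2$ and the point is not cDV. The same argument applies to $c^2-4l_1l_2g$. After scaling, the two discriminants therefore have a common square root
$$w=2q'x_0'+c'=l_2y_1-l_1y_2 .$$

Since $l_i\nmid c$, there are two divisorial valuations over the plane $l_i=0$, with $w=\pm c$. One that is a divisor on $V'$ has a surface as its centre on $V$. The equations of $V$ then give $w=-c$ if $i=1$, and $w=c$ if $i=2$.

Thus at most one of the two lies on $V'$, which forces $l_i\mid q'$. As $l_i$ does not divide the discriminant, $l_i\nmid c'$. So the section $l_i=0$ of $V'$ dominates the plane, and $w=c'$ on it. Hence $c'\equiv-c\pmod{l_1}$ and $c'\equiv c\pmod{l_2}$. This gives $2c\in(l_1,l_2)$, a contradiction. ∎

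## 3 Test classes and surface methods

From now on $X$ is a factorial quartic with only $cA_1$ points.

**3.1.** Every birational map between 3-fold Mori fibre spaces is a composite of Sarkisov links [Co95]. A link from $X$ starts with an extremal divisorial contraction $(E\subset W)\to X$, where $W$ is terminal. Fix one. Write $v=\operatorname{ord}_E$, let $a$ be the discrepancy, and put
$$B=-K_W=A-aE.$$
By [AK, §2], $W$ is a Mori dream space, its small $\mathbb Q$-factorial modifications are terminal, and $B$ lies in the interior of its movable cone.

It follows that there is a mobile system $\mathcal H\sim n(A-a'E)$ on $W$, with $a'>a$, such that $\operatorname{mult}_C\mathcal H\le n$ for every curve $C$. To see this, choose a small modification $W'$ on which $B-\varepsilon E$ is ample for all small $\varepsilon>0$, and take a very ample multiple. If $F$ is the divisor obtained by blowing up a base curve $C\subset W$, then $\operatorname{mult}_C\mathcal H/n$ tends to $1-a(F,W')<1$ as $\varepsilon\to0$.

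The next lemma is a version of the test class method of [CPR, §5]; see also [Ry, §§2–4] for its use on curves, alongside the surface methods of [CM].

**3.2 Lemma.** *Let $M$ be a nef class on $W$.*

(a) *If $MA^2>0$, then $MB^2>0$.*

(b) *If $T$ is effective and $MAT>0$, then $MBT>0$.*

(c) *$B|_S$ is big for every prime divisor $S\ne E$.*

(d) *Suppose the centre of $E$ is a point. Let $\mathcal T$ be a mobile system on $X$ of forms of degree $d$ with $v\ge c>0$. Suppose its base curves are lines, and that the generic lengths of its base scheme along them add up to $e$. Then*
$$4d-a^2cE^3+(a-1)e>0 .$$

*Proof.* The class $B$ is a positive combination of $\mathcal H$ and $A$. This gives (a), (b) and (c).

For (d), take a general $H\in\mathcal H$ and then a general $T\sim dA-cE$ from $\mathcal T$. A curve with $BC<0$ is a base curve of $\mathcal H$ not lying in $E$. It therefore lies on $T$ only if it is a base line $L$ of $\mathcal T$, and then $BL\ge1-a$.

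If the base scheme has length $e_L$ along $L$, its ideal generically contains $\mathcal I_L^{e_L}$. So $L$ occurs in $H\cdot T$ with multiplicity at most $ne_L$. Therefore
$$n(4d-aa'cE^3)=BHT\ge-(a-1)ne,$$
and (d) follows from $a'>a$. ∎

**3.3 Lemma.** *Suppose sections of multiples of $B$ define a morphism of degree 2 from $W$ to a weighted projective 3-space. Then the link ends at $X$.*

*Proof.* Let $Z$ be the Stein factorisation. The morphism $W\to Z$ is small, because $B$ is in the interior of the movable cone. So the Galois involution acts on $W$ as an isomorphism in codimension 1. Its invariant part in $\operatorname{Cl}W\otimes\mathbb Q\simeq\mathbb Q^2$ has rank 1. It therefore exchanges the two edges of the movable cone, and with them the two ends of the link. ∎

**3.4 Lemma.** *Let $G=\sum_{i\ge0}m_iC_i$ be an effective big divisor on a normal projective surface.*

(a) *Some $GC_i$ is positive.*

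(b) *Suppose $m_0=1$, and that $GC_i=-\beta_i<0$ and $C_0C_i\ge\frac12$ for all $i\ge1$. Then*
$$GC_0>\sum_{i\ge1}\frac{m_i\beta_i}{1+2\beta_i}.$$

*Proof.* By Zariski decomposition, the quadratic form
$$\Big(\sum\xi_im_iC_i\Big)^2=\sum\xi_i^2m_i\,GC_i-\sum_{i<j}(\xi_i-\xi_j)^2m_im_j\,C_iC_j$$
takes a positive value. This gives (a). For (b), use $\beta\xi^2+\frac12(\xi-\xi_0)^2\ge\beta\xi_0^2/(1+2\beta)$. ∎

**3.5 Lemma.** *Let $\Pi$ be a plane and $S$ the section of $X$ by a general hyperplane containing $\Pi$. Then $S$ is normal. Let $C,C'$ be distinct components of $X\cap\Pi$ through a point $O$, with $C$ smooth at $O$. Then*
$$(CC')_{S,O}\ge\tfrac12\operatorname{mult}_OC'.$$
*If $C'$ is also smooth at $O$, then $(CC')_{S,O}\ge\frac12(CC')_{\Pi,O}$.*

*Proof.* Only one hyperplane is tangent to $X$ at a given smooth point. With Bertini's theorem, this proves normality. It also proves the inequalities when $X$ is smooth at $O$.

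Suppose $X$ is singular at $O$. Take affine coordinates $t,u,w,w'$ at $O$, with $\Pi=\{w=w'=0\}$ and $t,u$ general, and put $S_\lambda=\{w'=\lambda w\}$. The quadratic part of $f$ has rank at least 3, and so has rank at least 2 on a general hyperplane of the pencil. It is therefore nondegenerate on $\{t=0\}$, and on $\{t=0,\ w'=\lambda w\}$ for $\lambda$ in a small disc.

Let $\gamma_\lambda(t)$ be the critical point of $f$ on $\{t=\text{const},\ w'=\lambda w\}$. The Morse lemma identifies $S_\lambda$ with $xy=f(\gamma_\lambda(t))$. Shrinking the disc, we may assume that $N=\operatorname{ord}f(\gamma_\lambda)$ and $e=\operatorname{ord}w(\gamma_\lambda)$ are constant.

We claim that $e\ge N/2$. Along $\gamma_\lambda$ we have
$$f_u=0,\qquad f_w=-\lambda f_{w'},\qquad \partial_\lambda\big(f(\gamma_\lambda)\big)=wf_{w'} .$$
So $f_u,f_w,f_{w'}$ vanish there to order at least $N-e$. Together with $t$, they form local coordinates on $\mathbb C^4$. Hence $\gamma_\lambda$ is independent of $\lambda$ modulo $t^{N-e}$. The relation $w'=\lambda w$ now gives $e\ge N-e$, as claimed.

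Write $S=\{xy=t^N\}$, so that $w\in(x,y,t^e)$. Suppose $N\ge3$. Since $w\notin\mathfrak m^2$, we may assume that the coefficient of $x$ in $w$ is a unit. Every branch of $w=0$ then has $\operatorname{ord}x\ge\operatorname{ord}y$, because otherwise the term in $x$ could not cancel. Define the *position* of the branch to be
$$\rho=\max(1,\operatorname{ord}y/\operatorname{ord}t)\in[1,N/2].$$
If $N=2$, put $\rho=1$.

Let $e_1,\dots,e_{N-1}$ be the exceptional chain of the minimal resolution, numbered so that $y$ has order $j$ on $e_j$. The strict transform of a branch of multiplicity $\mu$ meets only $e_{\lfloor\rho\rfloor}$ and $e_{\lceil\rho\rceil}$, with total multiplicity $\mu$ and mean index $\rho$. In particular, $C$ has an integral position $k$. Inverting the intersection matrix shows that a branch $C''$ of $C'$ contributes
$$\widetilde C\widetilde C''+\mu\,\frac{\min(k,\rho)\,(N-\max(k,\rho))}{N}\ \ge\ \widetilde C\widetilde C''+\frac\mu2\min(k,\rho).$$
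This proves the first inequality.

If $C'$ is smooth, the two curves pass together through exactly $\min(k,\rho)$ of the singular points blown up in the resolution. So $(CC')_{\Pi,O}=\min(k,\rho)+\widetilde C\widetilde C'$, and the second inequality follows. ∎

## 4 Links centred on curves

Suppose the centre of $E$ is a curve $\Gamma$ of degree $d$. Then $a=1$ and $v=\operatorname{ord}_\Gamma$. Lemma 3.2(a) gives $AB^2=4-d>0$, so $\Gamma$ is a line, a conic, a plane cubic or a twisted cubic. We show that the link ends at $X$. The formula for $E^3$ in 4.1 and the use of a quadric cone in 4.3 are due to Mella [Me].

**4.1 Smooth rational centres.** Suppose $\Gamma\simeq\mathbb P^1$. Let $k=\sum k_O$ be the number of zeros of the section $df$ of $\mathcal N^*_{\Gamma/\mathbb P^4}\otimes\mathcal O(4A)$. At $O\in\Gamma$, choose coordinates with $\Gamma=\{x=y=z=0\}$ and $f\equiv t^{k_O}x$ modulo $\mathcal I_\Gamma^2$. For the weights $\operatorname{wt}(x,y,z,t)=(2,1,1,0)$, the initial form of $f$ is
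$$t^{k_O}x+q_t(y,z).$$
If $k_O>0$, then $q_0\neq0$, since the quadratic part of $f$ has rank at least 3. So the initial form is irreducible, these weights define $v$, and $W$ is locally the weighted blowup. There are three consequences.

(i) $EC\ge\frac12\operatorname{length}(C\cap\Gamma)$ for any smooth curve $C\ne\Gamma$ on $X$.

(ii) $\mathcal I_\Gamma$ generates $\mathcal O_W(-E)$, except at the points $y=z=t=0$ of $E$ over $\operatorname{Sing}X$.

(iii) $E^3=2-d-k/2$, and hence $B^3=2-2d+k/2$.

For (iii), put $\mathcal G_m=\mathcal I_\Gamma^{(m)}/\mathcal I_\Gamma^{(m+1)}$, so that $\deg\mathcal G_m=m^2E^3/2+O(m)$. The rank 2 bundle $\mathcal G_1$ has degree $2-d-k$. By the local equation, $\operatorname{Sym}^m\mathcal G_1\subset\mathcal G_m$ has colength $km^2/4+O(m)$. Comparing leading terms gives the formula.

**4.2 Lines.** Let $\Gamma=\{x_2=x_3=x_4=0\}$. By (ii), $B$ is nef, so $B^3=k/2>0$ by 3.2(a). If $k=3$, some linear form has $v\ge2$. Then $T=A-2E$ is effective, with $BAT=2$ and $B^2T=0$, contrary to 3.2(b).

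If $k=2$, then $f\equiv\varphi(x_0,x_1)\,u$ modulo $\mathcal I_\Gamma^2$, where $\varphi$ and $u$ are quadrics. The form $u$ serves as the local coordinate $x$ in 4.1. Hence $(x_2,x_3,x_4,u)$ defines a morphism $W\to\mathbb P(1,1,1,2)$ of degree $2B^3=2$.

If $k=1$, write
$$f=x_1h+x_0^2q+x_1p+f',\qquad h=x_0^2l_0+x_1l.$$
Here $l_0,l\in\mathcal I_\Gamma$ have degrees 1 and 2, while $q,p\in\mathcal I_\Gamma^2$ and $f'\in\mathcal I_\Gamma^3$. Now $h$ serves as $x$. The quartic $u=l_0(h+p)-ql$ satisfies
$$x_0^2u+lf=h(h+p)+lf'.$$
So $u$ is a section of $4B$ that does not vanish at the point in (ii). Hence $(x_2,x_3,x_4,u)$ defines a morphism $W\to\mathbb P(1,1,1,4)$ of degree $4B^3=2$.

In both cases Lemma 3.3 applies.

**4.3 Twisted cubics.** Let $\Gamma\subset\{x_4=0\}$. Its conormal bundle in $\mathbb P^4$ is $\mathcal O_{\mathbb P^1}(-5)^2\oplus\mathcal O_{\mathbb P^1}(-3)$, with the last summand corresponding to $dx_4$.

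If $df$ lies in that summand, then $v(x_4)\ge2$ and $AB(A-2E)=-2$, contrary to 3.2(b). Otherwise $k\le7$. By (ii) the class $2A-E$ is nef, and $(2A-E)B^2=k/2-3$. So $k=7$, and $df=\varphi\cdot(\nu,s_2)$, where $\nu\in\mathbb C^2$ is a nonzero constant and $s_2$ is a binary form of degree 2.

The 3-dimensional space of quadrics through $\Gamma$ in $\mathbb P^3$ embeds, by differentiation, in $\mathbb C^2\otimes H^0(\mathcal O_{\mathbb P^1}(1))$. So one of them, $Q_0$, has differential $s_1\nu$ with $s_1$ linear. It is the cone over $\Gamma$ with vertex at the zero of $s_1$. Choose a linear form $m$ with $m|_\Gamma=s_1s_2$. Then $Q=Q_0+mx_4$ has $v(Q)\ge2$.

Let $S\sim B$ and $T\sim2B$ be defined by $x_4$ and $Q$. We check that $S\cap T$ contains no curve of $E$. For degree reasons $Q_0|_S$ vanishes to order exactly 2 along $\Gamma$, which excludes curves dominating $\Gamma$. In 4.1 we may take $y=x_4$. The weight 2 part of $Q$ restricts to $y=t=0$ as $s_1(O)x+cz^2$, and $c\neq0$ when $s_1(O)=0$, because $Q_0$ has rank 3. This excludes curves in fibres.

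Thus $T|_S$ is the strict transform $\Delta$ of a curve of degree 2, and $B\Delta=2B^3=-1$. If $\Delta$ has two components, they are rulings of $Q_0$. Each then meets $\Gamma$ in length 2, and so has $B$-degree at most 0 by (i). In every case, 3.4(a) contradicts 3.2(c).

**4.4 Plane curves occurring simply.** Suppose $\Gamma$ spans a plane $\Pi$ and has multiplicity 1 in $G=X\cap\Pi$. Take $S\subset X$ as in 3.5. The image of $\mathcal H$ on $X$ has multiplicity greater than $n$ along $\Gamma$, so $A-\Gamma\sim G-\Gamma$ is big on $S$.

Every component $C$ of $G-\Gamma$ is smooth, and 3.5 gives $\Gamma C\ge\deg C$. For a conic $\Gamma$, this follows from $(\Gamma C)_\Pi=2\deg C$. For a cubic, $C$ is a line; we get $\Gamma C\ge1$ if $C$ passes through a singular point of $\Gamma$, and $\Gamma C\ge3/2$ otherwise. Hence $(G-\Gamma)C\le0$ for all $C$, contrary to 3.4(a).

**4.5 Double conics.** The remaining case is $X\cap\Pi=2\Gamma$, where $\Pi=\{x_3=x_4=0\}$ and $\Gamma$ is a conic $g=0$. Along $\Gamma$,
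$$df=\varphi\cdot(\alpha\,dx_3+\beta\,dx_4),$$
with $\alpha,\beta$ coprime of degree $6-k$. If $k=6$, some linear form has $v\ge2$, and $AB(A-2E)=0$ contradicts 3.2(b).

In 4.1 we may take $(x,y)=(x_3,x_4)$ as ideals, and $z=g$. The base locus of the pencil $\langle x_3,x_4\rangle\subset|B|$ is then the irreducible curve
$$\Sigma=\{y=t^{k_O}x+z^2=0\}\subset E.$$
So $B\Sigma$ has the sign of $B^3=k/2-2$. Applying 3.2(c) and 3.4(a) to a member of the pencil gives $k=5$.

Choose coordinates with $\Gamma=(\sigma^2:\sigma\tau:\tau^2:0:0)$ and $(\alpha,\beta)=(\sigma,\tau)$. The quadrics
$$Q_1=x_0x_3+x_1x_4,\qquad Q_2=x_1x_3+x_2x_4$$
are sections of $2B$. They restrict to $\Sigma$ as $\sigma x$ and $\tau x$, and $x$ has no zero on $\Sigma$. So $(x_3,x_4,Q_1,Q_2)$ defines a morphism $W\to\mathbb P(1,1,2,2)$ of degree $4B^3=2$, and Lemma 3.3 applies.

**4.6 Example.** This last link does occur. Take $g=x_0x_2-x_1^2$ and
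$$f=g^2+Q_1R_1+Q_2R_2+x_3^2R_3+x_3x_4R_4+x_4^2R_5,$$
with general quadrics $R_i$. By Bertini's theorem and the local form in 4.1, the singularities of $X$ are five nodes on $\Gamma$. A quartic with at most eight nodes is factorial [Ch].

In the chart $x_4=1$ of $\mathbb P^4$, the fibres of $(x_3,Q_1,Q_2)$ are lines with parameter $x_0$, on which $f$ has degree at most 2. Varying $R_5$ shifts its three coefficients by arbitrary constants, so only finitely many of these lines lie on $X$. Neither $E$ nor $\{x_4=0\}$ is contracted, since $B^2E=3/2$ and $B^3=1/2$.

The Galois involution therefore acts on $W$ as an isomorphism in codimension 1. It sends $E$ to $6B-E$, and so sends $|A|$ to a mobile system of degree 7 with multiplicity 8 along $\Gamma$.

## 5 Links centred on points

We now assume that $X$ contains no vertex line, and that the centre of $E$ is a point $P$.

**5.1 The possible extractions.** If $X$ were smooth at $P$, the intersection on $X$ of two general members of $\mathcal H$ would have multiplicity greater than $4n^2$ at $P$, by the $4n^2$-inequality [Co00]. This exceeds its degree. So $P$ is singular.

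By Kawakita's classification [Ka], there are analytic coordinates in which $X=\{xy+z^2+t^N=0\}$ and $W$ is one of the following weighted blowups.

* The weights of $(x,y,z,t)$ are $(r,2a-r,a,1)$, with $r\le a\le N/2$ and $r,a$ coprime. Here $E^3=2/(r(2a-r))$.
* $N=3$ and the weights are $(1,5,3,2)$. Here $a=4$ and $E^3=1/5$.

The class $A-E$ is always nef. For a curve $C\subset X$, the number $EC$ is the sum, over the branches at $P$, of the least ratio of order to weight among $x,y,z,t$.

If $a=1$, projection from $P$ is a morphism $W\to\mathbb P^3$ of degree 2, and Lemma 3.3 applies. It remains to exclude $a\ge2$.

Put $P=(1:0:0:0:0)$, and choose $x_1,x_2,x_3,x_4$ agreeing to first order with $t,x,z,y$ respectively. Put
$$\ell=\{x_2=x_3=x_4=0\},\qquad\Pi=\{x_3=x_4=0\},\qquad G=X\cap\Pi .$$
Then $\ell$ is the vertex line. We use the same letters for curves and their strict transforms.

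Consider the first type of blowup. If $r\ge2$, then $x_2,x_3,x_4$ have $v\ge2$. As $\ell\not\subset X$, the class $A-2E$ is nef. But
$$(A-2E)B^2=4-\frac{4a^2}{r(2a-r)}\le0,$$
contrary to 3.2(a). If $r=1$ and $a\ge4$, then $(A-E)B^2=4-2a^2/(2a-1)<0$, again a contradiction. This leaves the weights $(1,3,2,1)$, $(1,5,3,1)$ and $(1,5,3,2)$.

In the first two cases, write
$$x_4=y-p(x,t)+\cdots,\qquad x_3=z-p'(x,t)+\cdots,$$
where $p,p'$ are quadratic forms and the omitted terms have weight at least 3. We identify binary forms in $x,t$ with forms in $x_2,x_1$. Then $G$ has equation $x_0x_2p+g_4=0$ for a binary quartic $g_4$, and $x\nmid g_4$ since $\ell\not\subset X$. Restricting the local equation to $\ell$ gives
$$x\mid p\quad\Longrightarrow\quad p'(0,1)^2+\epsilon\neq0,\tag{$*$}$$
where $\epsilon=1$ if $N=4$, and $\epsilon=0$ otherwise.

**5.2 Lemma.** *The weights $(1,3,2,1)$ do not occur.*

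*Proof.* Here $a=2$ and $E^3=2/3$. If $p=0$, then $v(x_4)\ge3$, and $(A-E)B(A-3E)=0$ contradicts 3.2(b). So $p\neq0$.

The pencil $\langle x_3,x_4\rangle$ lies in $|B|$. Its base locus on $E=\{xy+z^2+\epsilon t^4=0\}$ is $\{p=0,\ z=p'\}$, which is finite by $(*)$. Hence $B|_S\sim G$ on a general member $S$, and $BG=B^3=-4/3$.

The plane quartic $G$ has a triple point at $P$. So $G=C_0+\sum m_iL_i$, where the $L_i$ are the lines of $G$ through $P$ and $C_0$ is irreducible. Since $L_i\ne\ell$, the orders of $x,z,y$ on $L_i$ are respectively $1$, at least $2$ and at least $3$. Thus $EL_i=1$ and $BL_i=-1$. With $m=\sum m_i$, we get $BC_0=m-4/3$.

The tangent cone of $G$ contains $\ell$, so $C_0$ has a branch tangent to $\ell$. In particular $C_0$ is not a line, and $m\le2$. Lemma 3.4(a) forces $m=2$.

Now $C_0$ is a conic tangent to $\ell$ at $P$, so it meets each $L_i$ at a second point. By 3.5, $C_0L_i\ge\frac12$. Lemma 3.4(b) gives $2/3>2/3$, a contradiction. ∎

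**5.3 Lemma.** *The weights $(1,5,3,1)$ do not occur.*

*Proof.* Here $a=3$, $N\ge6$ and $E^3=2/5$. By $(*)$, $p$ and $p'$ are not both zero. Put $\Lambda=\gcd(p,p',g_4)$, so that $x\nmid\Lambda$. The quadrics
$$x_0x_4+p,\qquad x_0x_3+p',\qquad x_ix_3,\ x_ix_4\quad(1\le i\le4)$$
have $v\ge3$. Away from $P$, they cut out $\{\Lambda=0\}\subset\Pi$ on $X$. Lemma 3.2(d) gives $-14/5+2\deg\Lambda>0$, so $\deg\Lambda=2$.

*Case 1: $p\ne0$.* Then $p'=cp$ and $G=C_0+\{p=0\}$. Here $C_0$ is a conic tangent to $\ell$ at $P$, and it is irreducible because $\ell\not\subset X$. Each line $L$ of $\{p=0\}$ has $EL=1$, so $BL=-2$.

The form $x_3-cx_4$ is a section of $B$, with initial form $z$ plus a cubic in $x,t$. A general member $S\sim A-2E$ of $\langle x_3,x_4\rangle$ has initial form proportional to $p$. These two forms have finitely many common zeros on $E$, so $B|_S\sim G$.

Thus $BG=B^2S=-16/5$ and $BC_0=4/5$. As in 5.2, Lemmas 3.5 and 3.4(b) give $4/5>2\cdot2/5$, a contradiction.

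*Case 2: $p=0$.* Let $u$ be the valuation with weights $(1,3,2,1)$. The $u$-initial forms of $x_3$ and $x_4$ are
$$z-\Lambda\qquad\text{and}\qquad y-z\lambda-\kappa,$$
where $\Lambda=p'$, and $\lambda,\kappa$ are binary forms of degrees 1 and 3. If $\kappa=0$, then $v(x_4)\ge4$ and $(A-E)B(A-4E)<0$, contrary to 3.2(b). So $\kappa\ne0$.

Give $x_0,\dots,x_4$ the weights $0,1,1,2,3$. The lowest weight part of $f$ is, up to a scalar,
$$f_0=x_0^2x_2x_4+x_2\big((x_0x_3+\Lambda)\lambda+\kappa\big)+(x_0x_3+\Lambda)^2 .$$
In particular $g_4=x(\Lambda\lambda+\kappa)+\Lambda^2$, so $\kappa=\Lambda m$ for a linear form $m$. The polynomial $f_0$ is irreducible, since it is linear in $x_4$ and divisible by neither $x_0$ nor $x_2$.

We show that $v(F)\le3n$ for every nonzero form $F$ of degree $n$ on $X$. This contradicts the existence of $\mathcal H$.

Let $F_0\in\mathbb C[x_0,\dots,x_4]/(f_0)$ be the initial form of $F$, of weight $h=u(F)$. Setting $x_0=1$ and $y=-z^2/x$, regard it as a nonzero element of $\mathbb C[x^{\pm1},t,z]$. Let $j$ be its order along $z=0$. After eliminating $y$, both $u$ and $v$ are monomial in $x,t,z$, with weights $(1,1,2)$ and $(1,1,3)$. Hence $v(F)\le h+j$, and it suffices to prove
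$$h+j\le3n .$$
The form $x_4$ has $(n,h,j)=(1,3,0)$. So we may assume that $F_0$ is not divisible by $x_4$, and then $h\le2n$.

Suppose first that $m\nmid\Lambda$. The closure of the surface $y=z=0$ on $\{f_0=0\}$ is
$$x_0x_3+\Lambda=x_0x_4-x_3m=0,$$
because this intersection has no component in $x_0=0$. It has degree 4, so Bézout's theorem gives $j\le n$, as required.

Suppose now that $m\mid\Lambda$, so that $x\nmid\kappa$. The equation $x_4=0$ defines the curve
$$\Sigma=\{z^2+xz\lambda+x\kappa=0\}\subset\mathbb P(1,1,2).$$
It is integral by Eisenstein's criterion, it has degree 2, and $F_0|_\Sigma\neq0$.

We claim that some branch $\beta$ of $\Sigma$, at a point with $x\neq0$ and $z=0$, satisfies $\operatorname{ord}_\beta x_3\le\operatorname{ord}_\beta z$. The orders of $z$ on these branches add up to 3, and $x_3$ has 4 zeros on $\Sigma$. If the claim failed, there would be just one such branch, with $\operatorname{ord}z=3$ and $\operatorname{ord}x_3=4$. Then $\kappa$ would be a cube, and so $\Lambda$ would be a square. But $\Lambda=z-x_3$ would have odd order. This proves the claim.

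Put $i=\max(h-n,0)$. Every monomial in $x_0,\dots,x_3$ of degree $n$ and weight $h$ is divisible by $x_3^i$. So $F_0|_\Sigma=x_3^iF_1$, with $F_1$ of weight $h-2i$. Therefore
$$j\operatorname{ord}_\beta z\le i\operatorname{ord}_\beta x_3+2(h-2i).$$
This gives $j\le2h-3i\le3n-h$. ∎

**5.4 Lemma.** *The weights $(1,5,3,2)$ do not occur.*

*Proof.* Here $a=4$ and $E^3=1/5$. The forms $x_1,x_3,x_4$ have $v\ge2$. Let $L$ be the line they define.

If $L\subset X$, then on $L$ we have $\operatorname{ord}x=1$ and $\operatorname{ord}t\ge2$. The local equation gives $EL=3/5$ if $\operatorname{ord}z=2$, and $EL=1$ if $\operatorname{ord}z\ge3$. Unless $L\subset X$ and $EL=1$, the class $A-\frac53E$ is nef and has negative degree on $B^2$. So $L\subset X$, $EL=1$ and $BL=-3$.

Since $x_3$ and $x_4$ vanish on $L$, their expansions contain no term $x^2$. So $v(x_3)=3$ and $v(x_4)\ge3$. After changing $y$, we can use the initial forms of $x_1,x_2,x_3$ as coordinates on the exceptional divisor:
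$$E=\{x_2y+x_3^2+x_1^3=0\}\subset\mathbb P(1,5,3,2)_{x_2,y,x_3,x_1}.$$

The quadrics $x_2x_3$, $x_2x_4$, $x_1^2$, $x_3^2$, $x_4^2$ have $v\ge4$. If $L$ has multiplicity 1 in $G$, their base scheme on $X$ is generically the reduced line $L$. Lemma 3.2(d) then gives $8-64/5+3>0$, which is false.

So $L$ is a multiple component of $G$, and
$$f|_\Pi=x_1^2\big(x_0(x_1+c'x_2)+c''x_2^2+x_1\lambda\big)$$
with $\lambda$ linear in $x_1,x_2$. Let $c$ be the coefficient of $x_0x_2^2x_3$ in $f$. The terms of $f$ of weight at most 5 show that
$$v(x_4+cx_2x_3+c'x_1^2)\ge5 .$$
If $c=c'=0$, then $(A-E)B(A-5E)=0$ contradicts 3.2(b). So $v(x_4)=4$.

*Case 1: $c'\neq0$.* Let $S\sim A-3E$ be general in $\langle x_3,x_4\rangle$. The initial forms of $x_3$ and $x_4$ have finitely many common zeros on $E$. So $B|_S\sim G$ and $BG=-28/5$.

Write $G=2L+C$. The conic $C$ is smooth at $P$ and transverse to $L$ there, and $BC=2/5$. If $C$ is irreducible, Lemmas 3.5 and 3.4(b) give $2/5>6/7$. Otherwise $C=L_0+L_1$ with $P\notin L_0$, so $BL_0=1$ and $BL_1=-3/5$. The same lemmas give $1>6/7+3/11$. Both inequalities are false.

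*Case 2: $c'=0$ and $c\ne0$.* We work on the special surface $S\sim B$ defined by $x_4$. It is generically smooth along $L$, because $c\ne0$. We have $E|_S=\Sigma+\Sigma'$, where $\Sigma=\{x_3=0\}$ and $\Sigma'=\{x_2=0\}$ are integral curves in $E$. Moreover, $E\Sigma=-3/5$ and $B\Sigma=12/5$.

The form $x_3$ has order 3 along $\Sigma'$. Along $\Sigma$ it has order 4, as we see from the equation
$$x_3(cx_2^2+\cdots)=-x_1^2(x_1+c''x_2^2)+\cdots$$
on $S$. Hence $A|_S\sim G+4\Sigma+3\Sigma'$, and
$$B|_S\sim G-\Sigma' .$$
In particular $G$ is big on $S$.

If $c''\ne0$, then $G=2L+C$ with $C$ an irreducible conic tangent to $L$ at $P$. Both curves have $E$-degree 1 and miss $\Sigma'$. So $GL=-3$ and $GC=-2$, contrary to 3.4(a).

If $c''=0$, then $G=3L+L_0$ with $P\notin L_0$. Thus $GL=-3$ and $GL_0=1$. Putting $\gamma=LL_0$, we obtain
$$L^2=-1-\gamma/3,\qquad L_0^2=1-3\gamma.$$
Lemma 3.4(b) rules out $\gamma\ge1/2$, since $1<9/7$. The Hodge index theorem gives $L_0^2\le(AL_0)^2/4=1/4$, so $\gamma\ge1/4$.

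Next, $L\Sigma=EL=1$. From $B\Sigma=3-\Sigma\Sigma'$ we get $\Sigma\Sigma'=3/5$, and hence $\Sigma^2=-6/5$. The divisor $D=L+L_0+\frac56\Sigma$ therefore satisfies
$$DL=\frac{4\gamma-1}6\ge0,\qquad DL_0=1-2\gamma>0,\qquad D\Sigma=0 .$$
So $D$ is nef and numerically nontrivial. But $BD=-3+1+2=0$, which is impossible because $B|_S$ is big. ∎

**5.5 Proof of Theorem 1.3.** By Section 4, every link centred on a curve ends at $X$. By 5.1–5.4, so does every link centred on a point. The factorisation recalled in 3.1 now shows that every Mori fibre space birational to $X$ is isomorphic to $X$. ∎
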